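\documentclass[11pt,leqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bary}{\operatorname{bar}}
\newcommand{\gH}{\gamma_{\mathrm{H}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Bernoulli shifts are expanders with respect to all Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

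\begin{abstract}
Gromov and Mendel--Naor asked whether graphs of bounded degree can satisfy a uniform Poincar\'e inequality with respect to all Hadamard spaces. Random regular graphs do not. We prove that the Bernoulli shift over the $d$-regular tree does, with the Ramanujan constant. More generally, for any dynamics that permutes and resamples independent coordinates, the spectral gap with respect to Hadamard spaces equals the classical one. We do not settle the question for finite graphs, but we show that the best Poincar\'e constant of bounded-degree graphs on $n$ vertices has order either $1$ or $\log n$. In the second case, every finitely generated residually finite group acts properly on a Hadamard space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonlinear spectral gaps}

Let $A$ be a symmetric stochastic matrix indexed by a finite set $V$, and let $(M,\varrho)$ be a metric space. For $f\colon V\to M$ put
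\[
\cR(f):=\frac1{|V|^2}\sum_{u,v\in V}\varrho\big(f(u),f(v)\big)^2,\qquad
\cE_A(f):=\frac1{|V|}\sum_{u,v\in V}A(u,v)\,\varrho\big(f(u),f(v)\big)^2 .
\]

\begin{definition}[Nonlinear spectral gap \cite{MN14}]
Let $G$ be a regular multigraph on $V$ with normalized adjacency matrix $A$. The least $\gamma\in[0,\infty]$ such that $\cR(f)\le\gamma\,\cE_A(f)$ for all $f\colon V\to M$ is denoted by $\gamma(G,\varrho^2)$. We write $\gH(G)$ for the supremum of $\gamma(G,\varrho^2)$ over all Hadamard (that is, complete $\mathrm{CAT}(0)$) spaces.
\end{definition}

Answering a question of Kleinberg, Altschuler, Dodos, Tikhomirov and Tyros \cite{ADTT25a} proved that this constant is bounded when $G$ and the target are independent random regular graphs. They later treated arbitrary finite targets chosen independently of $G$ \cite{ADTT25b}. Kleinberg's question arose from the work of Mendel and Naor \cite{MN15}, who obtained expanders with respect to random graphs by passing through a Hadamard space; see also \cite{EMN25}. Behind these results lies the following problem.

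\begin{problem}[Gromov \cite{Gr03}, Mendel--Naor \cite{MN15}]\label{prob}
Do \emph{Hadamard expanders} exist? That is, are there regular multigraphs $G_n$ of bounded degree, with $|V_{G_n}|\to\infty$, such that $\sup_n\gH(G_n)<\infty$?
\end{problem}

The obvious candidates fail. Graphs of large girth can be placed in $\mathrm{CAT}(0)$ cones \cite{Gr03,Ko12}, and a random $d$-regular graph on $n$ vertices has $\gH\gtrsim(\log_d n)^2$ with high probability \cite{MN15}. On the other hand, some metric spaces do not embed coarsely into any Hadamard space \cite{EMN19}, though those examples do not have bounded geometry.

\subsection{Main results}

\subsubsection{}
Our first result solves the measure-theoretic version of Problem \ref{prob}, with the optimal constant. For a square-integrable random point $Y$ of a Hadamard space $(X,\varrho)$, let
\[ \Var(Y):=\min_{z\in X}\E\,\varrho(Y,z)^2 . \]

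\begin{theorem}[Spectral gap of Bernoulli shifts]\label{thm:bernoulli}
Let a countable group $\Gamma$ act on a countable set $I$, and let $\mu$ be a symmetric probability measure on $\Gamma$. Set
\[ \lambda:=\sup\Big\{\sum_{g}\mu(g)\langle \xi,\xi\circ g\rangle\colon \xi\in\ell_2(I),\ \|\xi\|=1\Big\}. \]
Let $\omega=(\omega_i)_{i\in I}$ be i.i.d.\ with values in a probability space $\Omega$. Then, for every Hadamard space $(X,\varrho)$ and every square-integrable $f\colon\Omega^I\to X$,
\begin{equation}\label{e:bern}
2(1-\lambda)\Var\big(f(\omega)\big)\le\sum_{g\in\Gamma}\mu(g)\,\E\,\varrho\big(f(\omega),f(\omega\circ g)\big)^2 .
\end{equation}
If $\Omega$ is nontrivial, the constant is optimal already for $X=\mathbb R$.
\end{theorem}

Take for $I=\Gamma$ the free product of $d\ge3$ groups of order two, whose Cayley graph is the $d$-regular tree $T_d$, and let $\mu$ be uniform on the generators. Then $\lambda=2\sqrt{d-1}/d$ by Kesten's theorem \cite{Ke59}. The $d$-regular measured graph obtained by joining $\omega$ to its shifts under the generators is the \emph{Bernoulli graphing} \cite{HLS14}. Theorem \ref{thm:bernoulli} says that it is Ramanujan with respect to every Hadamard space, although it has no cycles when $\Omega$ is atomless.

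This has a consequence for finite graphs. An \emph{$R$-local rule} is a square-integrable function $\Phi$ of an $\Omega$-labeling of the ball of radius $R$ in $T_d$ that is invariant under the automorphisms of that ball. For a $d$-regular graph $G$, let $V_R$ be the set of vertices whose ball of radius $R+1$ induces a tree, and let $E_R$ be the set of edges that meet $V_R$. Label the vertices of $G$ independently. Applying $\Phi$ around each vertex defines a random map $\boldsymbol f$ on $V_R$ and its neighbors.

\begin{corollary}[Local maps on random regular graphs]\label{cor:local}
For every $d$-regular graph $G$ with $V_R\ne\emptyset$ and every $R$-local rule with values in a Hadamard space,
\[
\E\bigg[\frac1{|V_R|^2}\sum_{u,v\in V_R}\varrho\big(\boldsymbol f(u),\boldsymbol f(v)\big)^2\bigg]\le
\frac{2d}{d-2\sqrt{d-1}}\;
\E\bigg[\frac1{|E_R|}\sum_{\{u,v\}\in E_R}\varrho\big(\boldsymbol f(u),\boldsymbol f(v)\big)^2\bigg].
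\]
If $d$ is fixed, $G$ is a uniformly random $d$-regular graph on $n$ vertices, and $(d-1)^R=o(\sqrt n)$, then $|V_R|=(1-o(1))n$ with high probability.
\end{corollary}

\begin{remark}
Both hypotheses are needed. Locality cannot be dropped, by the results quoted above. Nor can the curvature assumption. To see this, give each vertex $k$ independent marks, each present with probability $(d-1)^{-R}$. Let $\Phi\in\ell_\infty^k$ record, for each mark, the distance to the nearest vertex carrying it, truncated at $R$. Edges then have length at most $1$, while for large $k$ two distant vertices are mapped to distance $R$ with high probability.
\end{remark}

\begin{remark}
For $X=\mathbb R$, Theorem \ref{thm:bernoulli} is well known and follows from the orthogonal decomposition of $L_2(\Omega^I)$; see \cite{KT08,LN11,BSV15}. Snowflakes of Hadamard spaces embed into Hadamard spaces with bounded distortion \cite{EMN25}. Hence \eqref{e:bern} also holds, up to a constant factor, with squares replaced by $p$-th powers for any $0<p\le 2$, including $p=1$.
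\end{remark}

\subsubsection{}
For finite graphs we fall short of solving Problem \ref{prob}. Our second result shows that only two orders of growth are possible.

\begin{theorem}[Dichotomy for finite graphs]\label{thm:dichotomy}
There are absolute constants $C,c>0$ for which the following hold.
\begin{enumerate}
\item[(i)] There are explicit regular multigraphs $G_m$ on $2^m$ vertices $(m\ge2)$, of degree at most $C$, such that $\gH(G_m)\le Cm$.
\item[(ii)] If Hadamard expanders do not exist, then every $d$-regular multigraph $G$ on $n\ge2$ vertices satisfies $\gH(G)\ge c\log n/\log(2d)$.
\item[(iii)] If Hadamard expanders do not exist, then every finitely generated residually finite group has a metrically proper isometric action on a Hadamard space.
\end{enumerate}
\end{theorem}

\begin{remark}
Enflo's inequality for the cube and a path argument give $\gH(G_m)=O(m\log^2m)$ for the graphs in (i). The point of (i) is that it matches (ii): any further improvement to $o(m)$ would solve Problem \ref{prob} affirmatively. By (iii), so would a single finitely generated residually finite group with no proper action on a Hadamard space. This is much less than a fixed point property.
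\end{remark}

\subsection{Application to universal approximators}

Following \cite{BGS07}, a multigraph $U$ on $[k]$ is a \emph{$D$-universal approximator} for $\varrho^2$ if there is $s>0$ such that all $x_1,\dots,x_k\in M$ satisfy
\[
\frac1{k^2}\sum_{i,j}\varrho(x_i,x_j)^2\le\frac s{|E_U|}\sum_{\{i,j\}\in E_U}\varrho(x_i,x_j)^2\le\frac D{k^2}\sum_{i,j}\varrho(x_i,x_j)^2 .
\]

\begin{corollary}\label{cor:approx}
For every $k\ge3$ there is an explicit multigraph on $[k]$ with $O(k)$ edges that is an $O(\log k)$-universal approximator for $\varrho^2$ in every Hadamard space.
\end{corollary}

\subsection{Proof overview}

A Hadamard-valued function of independent variables has no orthogonal expansion. It does have \emph{influences}: let $\xi(i)$ be the root mean square distance by which $f$ moves when coordinate $i$ is resampled. Then $\xi\in\ell_2(I)$ whenever $f$ depends on finitely many coordinates.

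We smooth $f$ by resampling each coordinate with a small probability $h$ and taking the barycenter. Reshetnyak's inequality shows that, to first order, this lowers the right-hand side of \eqref{e:bern} by at least $h$ times the \emph{scalar} Dirichlet form of $\xi$. We would like the variance to drop by at most $h\|\xi\|^2$. That is false in general: in a tree, a function can lose its variance through many small steps along geodesics. It is true in a cone whose apex is the barycenter of $f$, and we can reduce to that case by passing to a tangent cone, as in \cite{Wa98,IN05}. Smoothing moves the barycenter, so we do not iterate. We apply one step to a map that is nearly extremal among \emph{all} Hadamard targets.

Parts (ii) and (iii) of Theorem \ref{thm:dichotomy} use a variant of the iterative constructions of Reingold--Vadhan--Wigderson \cite{RVW02} and Mendel--Naor \cite{MN14}. Our base graph need not satisfy any global Poincar\'e inequality, and the loss is linear in the relevant constant.

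\subsection{Arbitrary maps}

Local rules do not capture all structures on random regular graphs \cite{GS17}. So Corollary \ref{cor:local} leaves open the following extension of Kleinberg's question.

\begin{problem}
Fix $d\ge3$. Is there $C_d<\infty$ such that, for every finite subset $M$ of a Hadamard space, a random $d$-regular graph $G$ on $n$ vertices satisfies $\gamma(G,\varrho^2|_M)\le C_d$ with probability tending to $1$ as $n\to\infty$?
\end{problem}

\section{Background material}

\subsection{Graphs and permutations}

For a list $s=(s_1,\dots,s_d)$ of permutations of a finite set $V$, put
\[ \cE_s(f):=\frac1{d|V|}\sum_{j=1}^d\sum_{v\in V}\varrho\big(f(v),f(s_jv)\big)^2 . \]
This equals $\cE_A(f)$ for the $2d$-regular multigraph defined by the $s_j$ and their inverses. Conversely, by K\H{o}nig's theorem, the form $\cE_A$ of any $d$-regular multigraph equals $\cE_s$ for some list of $d$ permutations. The triangle inequality through a random point gives
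\begin{equation}\label{e:trivial}
\cE_A(f)\le4\,\cR(f).
\end{equation}

\subsection{Hadamard spaces}

Our references are \cite{BH99,St03}. All random points have separable range. Hadamard spaces are closed under rescaling, $\ell_2$-products and ultralimits.

The minimum defining $\Var(Y)$ is attained at a unique point $\bary(Y)$. For all $z\in X$ and all jointly defined $Y,Y'$,
\begin{gather}
\E\,\varrho(Y,z)^2\ge\Var(Y)+\varrho\big(\bary(Y),z\big)^2,\label{e:var}\\
\varrho\big(\bary(Y),\bary(Y')\big)\le\E\,\varrho(Y,Y').\label{e:contr}
\end{gather}
Any four points satisfy Reshetnyak's inequality
\begin{equation}\label{e:quad}
\varrho(p,y)^2+\varrho(x,q)^2\le\varrho(x,y)^2+\varrho(p,q)^2+2\varrho(x,p)\varrho(y,q).
\end{equation}

\subsection{Cones}

A \emph{Hadamard cone} is a Hadamard space that is a Euclidean cone. We write $o$ for its apex, $|x|:=\varrho(x,o)$, and $\langle x,y\rangle:=\frac12\big(|x|^2+|y|^2-\varrho(x,y)^2\big)$. Then $\langle x,ty\rangle=t\langle x,y\rangle$ for $t\ge0$.

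\begin{fact}\label{f:cone}
Let $Y$ be a finitely valued random point of a Hadamard space $X$.
\begin{enumerate}
\item[(a)] There is a $1$-Lipschitz map $L$ from $X$ to a Hadamard cone such that $\bary(LY)=o$ and $\Var(LY)=\Var(Y)$.
\item[(b)] If $X$ is a Hadamard cone, then $\E|Y|^2=|\bary(Y)|^2+\Var(Y)$.
\end{enumerate}
\end{fact}

\begin{proof}
Let $p=\bary(Y)$.

(a) The completed tangent cone at $p$ is a Hadamard cone. The logarithm map $L$ into it is $1$-Lipschitz and satisfies $|Lx|=\varrho(x,p)$; see \cite[Chapter II.3]{BH99}. By the minimality of $p$ and the first variation formula, $\E\langle LY,v\rangle\le0$ for every direction $v$ of a geodesic from $p$. By homogeneity and density, this holds for every $v$ in the cone. Hence $\E\,\varrho(LY,v)^2\ge\E|LY|^2=\Var(Y)$, with equality at $v=o$.

(b) The function $t\mapsto\E|Y|^2-2t\,\E\langle Y,p\rangle+t^2|p|^2$ equals $\E\,\varrho(Y,tp)^2$, so it is minimized on $[0,\infty)$ at $t=1$. Thus $\E\langle Y,p\rangle=|p|^2$, and the claim follows.
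\end{proof}

\subsection{Metric Markov cotype}

\begin{theorem}[Mendel--Naor \cite{MN13}]\label{t:cotype}
There is an absolute constant $N\ge1$ with the following property. Let $A$ be a symmetric stochastic matrix on a finite set $W$, let $t\ge1$ be an integer, and set $A_t:=\frac1t\sum_{r=1}^tA^r$. For every map $f$ from $W$ to a Hadamard space there is a map $g$ from $W$ to the same space such that
\[ \frac1{|W|}\sum_{w\in W}\varrho\big(f(w),g(w)\big)^2+t\,\cE_A(g)\le N^2\,\cE_{A_t}(f). \]
\end{theorem}

If $A$ satisfies $\cR\le B\,\cE_A$ for all Hadamard-valued maps, then the triangle inequality through $g$ gives
\begin{equation}\label{e:calculus}
\cR(f)\le N^2\Big(6+\frac{3B}t\Big)\,\cE_{A_t}(f).
\end{equation}

\section{Main technical results}

\subsection{Product dynamics}

\begin{definition}\label{d:dyn}
Let $I,K$ be countable sets. A \emph{product dynamics} is a countably supported probability measure $\nu$ on pairs $(a,b)$ of injections $I\to K$. For $\xi\in\ell_2(I)$, let $a_*\xi\in\ell_2(K)$ equal $\xi(i)$ at $a(i)$ and vanish outside $a(I)$. Set
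\[ \kappa(\nu):=\inf_{\|\xi\|=1}\sum_{a,b}\nu(a,b)\,\|a_*\xi-b_*\xi\|^2 . \]
For $f\colon\Omega^I\to X$ and i.i.d.\ $\omega=(\omega_k)_{k\in K}$, set
\[ \cE_\nu(f):=\sum_{a,b}\nu(a,b)\,\E\,\varrho\big(f(\omega\circ a),f(\omega\circ b)\big)^2 . \]
\end{definition}

Passing from $\omega\circ a$ to $\omega\circ b$ moves some coordinates and resamples the others. We write $\Var(f)$ for the variance of $f$ under the product measure.

\begin{proposition}[Transfer principle]\label{p:transfer}
For every product dynamics $\nu$, every Hadamard space $X$ and every square-integrable $f\colon\Omega^I\to X$,
\[ \cE_\nu(f)\ge\kappa(\nu)\Var(f). \]
\end{proposition}

The constant is optimal. Indeed, let $\psi\colon\Omega\to\mathbb R$ have mean $0$ and variance $1$, and take $f=\sum_i\xi(i)\psi(\omega_i)$. Then $\Var(f)=\|\xi\|^2$ and $\cE_\nu(f)=\sum\nu(a,b)\|a_*\xi-b_*\xi\|^2$.

\subsection{Expanders from a gain in entropy}

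\begin{proposition}\label{p:gain}
There is an absolute constant $C_0\ge1$ with the following property. Let $s$ be a list of $d$ permutations of a finite set $V$. Let $Q$ be a symmetric stochastic matrix on $V$ whose entries are at most $1/D$, and let $\gamma\ge1$. Assume that
\begin{equation}\label{e:hyp}
\cE_Q(f)\le\gamma\,\cE_s(f)\quad\text{for every map $f$ from $V$ to a Hadamard space.}
\end{equation}
If $\log D\ge C_0\gamma\log(2d)$, then Hadamard expanders exist.
\end{proposition}

\section{Proof of Proposition \ref*{p:transfer}}

\subsection{Preliminary tools}

We need a form of the contraction property of barycenters that retains an error term.

\begin{lemma}\label{l:defect}
Let $Y,Y'$ be jointly defined square-integrable random points of a Hadamard space, with barycenters $p,q$. Then
\[ \varrho(p,q)^2+\E\big(\varrho(Y,p)-\varrho(Y',q)\big)^2\le\E\,\varrho(Y,Y')^2 . \]
\end{lemma}

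\begin{proof}
Apply \eqref{e:quad} with $x=Y$ and $y=Y'$, and take expectations. By \eqref{e:var}, the left-hand side is at least $2\varrho(p,q)^2+\E\,\varrho(Y,p)^2+\E\,\varrho(Y',q)^2$. Now rearrange.
\end{proof}

Both $\sqrt{\cE_\nu(f)}$ and $\sqrt{\Var(f)}$ are Lipschitz functions of $f$ in the $L_2$ metric. Moreover, the maps that depend on finitely many coordinates, through a finite partition of $\Omega$, are dense in $L_2$. We may therefore assume that $\Omega$ is finite, with atoms of positive mass, and that $f$ depends only on the coordinates in a finite set $J\subseteq I$.

Fix such $\Omega$ and $J$, and suppose that there are nonconstant maps on $\Omega^J$. Put $m:=|J|$ and $\Delta:=2/\sqrt\pi$, where $\pi$ denotes the least mass of a point of $\Omega^J$. Let
\[ \kappa_J:=\inf\frac{\cE_\nu(f)}{\Var(f)}, \]
where the infimum is over \emph{all} Hadamard spaces $X$ and all nonconstant $f\colon\Omega^J\to X$. The triangle inequality through $\bary(f)$ gives $\kappa_J\le4$. We must show that $\kappa_J\ge\kappa(\nu)$.

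Call $f\colon\Omega^J\to X$ \emph{normalized} if $X$ is a Hadamard cone, $\bary(f)=o$ and $\Var(f)=1$. By Fact \ref{f:cone}(a) and rescaling, $\kappa_J$ is the infimum of $\cE_\nu(f)$ over normalized $f$. The image of a normalized map has diameter at most $\Delta$.

\subsection{One step of smoothing}

Let $f$ be normalized. For $\eta\in\Omega^J$ with the product law, let $\eta^j$ be obtained by resampling coordinate $j$. Define
\[ \xi(j):=\Big(\E\,\varrho\big(f(\eta),f(\eta^j)\big)^2\Big)^{1/2}\quad(j\in J), \]
and let $\xi=0$ on $I\setminus J$. If $\eta'$ is an independent copy of $\eta$, then changing one coordinate at a time gives
\begin{equation}\label{e:inf}
1=\Var(f)\le\E\,\varrho\big(f(\eta),f(\eta')\big)^2\le m\|\xi\|^2 .
\end{equation}

Fix $0<h\le1/(2m)$. Let $\tilde\eta$ equal $\eta^j$ with probability $h$ for each $j\in J$, and equal $\eta$ with the remaining probability $1-hm$. Then $\tilde\eta$ has the same law as $\eta$. Define $f_h(\eta)$ to be the barycenter of the conditional law of $f(\tilde\eta)$ given $\eta$. This is again a map on $\Omega^J$, and by \eqref{e:contr},
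\begin{equation}\label{e:move}
\varrho\big(f_h(\eta),f(\eta)\big)\le hm\Delta\quad\text{for every }\eta .
\end{equation}

\begin{lemma}\label{l:variance}
We have $\Var(f_h)\ge1-h\|\xi\|^2-h^2m^2\Delta^2$.
\end{lemma}

\begin{proof}
Apply Fact \ref{f:cone}(b) conditionally on $\eta$, and average. Since $\E|f(\tilde\eta)|^2=1$, we get
\[
\E|f_h(\eta)|^2=1-\E\,\varrho\big(f(\tilde\eta),f_h(\eta)\big)^2\ge1-\E\,\varrho\big(f(\tilde\eta),f(\eta)\big)^2=1-h\|\xi\|^2 .
\]
The inequality here is the minimality of the conditional barycenter. Since $\bary(f)=o$, \eqref{e:contr} and \eqref{e:move} give $|\bary(f_h)|\le hm\Delta$. Apply Fact \ref{f:cone}(b) once more, now to $f_h$.
\end{proof}

\begin{lemma}\label{l:energy}
We have $\cE_\nu(f_h)\le\cE_\nu(f)-h\,\kappa(\nu)\|\xi\|^2+8h^2m^2\Delta^2$.
\end{lemma}

\begin{proof}
Fix a pair $(a,b)$ and put $L:=a(J)\cup b(J)$, so that $|L|\le2m$. Write $F(\omega):=f(\omega\circ a)$ and $F_h(\omega):=f_h(\omega\circ a)$. Define $F'$ and $F'_h$ in the same way using $b$.

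Let $\omega^k$ be $\omega$ with coordinate $k$ resampled. Let $\tilde\omega$ equal $\omega^k$ with probability $h$ for each $k\in L$, and equal $\omega$ otherwise. Resampling a coordinate outside $a(J)$ does not change $F$, and $a$ is injective. Hence, given $\omega$, the barycenter of $F(\tilde\omega)$ is $F_h(\omega)$. Likewise, the barycenter of $F'(\tilde\omega)$ is $F'_h(\omega)$.

Apply Lemma \ref{l:defect} conditionally on $\omega$. Discard the contribution to the error term of the case in which no coordinate is resampled, and average over $\omega$. Since $\tilde\omega$ has the same law as $\omega$, we obtain
\[
\E\,\varrho(F_h,F'_h)^2\le\E\,\varrho(F,F')^2-h\sum_{k\in L}\E\Big(\varrho\big(F(\omega^k),F_h(\omega)\big)-\varrho\big(F'(\omega^k),F'_h(\omega)\big)\Big)^2 .
\]
By \eqref{e:move}, the expression in the large parentheses differs by at most $2hm\Delta$ from
\[ u_k:=\varrho\big(F(\omega^k),F(\omega)\big)-\varrho\big(F'(\omega^k),F'(\omega)\big). \]
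As $|u_k|\le\Delta$, its square is at least $u_k^2-4hm\Delta^2$. The two terms of $u_k$ have $L_2$ norms $a_*\xi(k)$ and $b_*\xi(k)$, so $\E u_k^2\ge\big(a_*\xi(k)-b_*\xi(k)\big)^2$. Therefore
\[ \E\,\varrho(F_h,F'_h)^2\le\E\,\varrho(F,F')^2-h\|a_*\xi-b_*\xi\|^2+8h^2m^2\Delta^2 . \]
Averaging with respect to $\nu$ proves the lemma.
\end{proof}

\subsection{Completion of the proof}

Suppose that $\kappa_J<\kappa(\nu)$. By the definition of $\kappa_J$, we have $\cE_\nu(f_h)\ge\kappa_J\Var(f_h)$. Combining this with Lemmas \ref{l:variance} and \ref{l:energy}, with \eqref{e:inf} and with $\kappa_J\le4$, we get
\[
\frac hm\big(\kappa(\nu)-\kappa_J\big)\le h\big(\kappa(\nu)-\kappa_J\big)\|\xi\|^2\le\cE_\nu(f)-\kappa_J+12h^2m^2\Delta^2 .
\]
Neither $m$ nor $\Delta$ depends on $f$ or on its target. Taking the infimum over normalized $f$ gives $\kappa(\nu)-\kappa_J\le12hm^3\Delta^2$. This is false for small $h$, and the proposition follows. \qed

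\section{Proof of Proposition \ref*{p:gain}}

\subsection{Preliminary tools}

With $N$ as in Theorem \ref{t:cotype}, set
\[ t:=\lceil10368\,\gamma N^2\rceil,\qquad q:=t(8d)^t . \]
Since $\log(16q^2)\le(4+8t)\log(2d)$, we can choose the absolute constant $C_0$ so that the hypothesis implies $D\ge16q^2$. In particular $|V|\ge2$.

Given $\sigma\colon V\to[q]$, call $z\in V$ \emph{good} if
\begin{equation}\label{e:good}
\sum_{z'\colon\sigma(z')=i}Q(z,z')\ge\frac1{2q}\quad\text{for every }i\in[q].
\end{equation}
For a uniformly random $\sigma$, the sum in \eqref{e:good} has mean $1/q$ and variance at most $1/(Dq)$. By Chebyshev's inequality and a union bound, a given $z$ fails to be good with probability at most $4q^2/D\le1/4$.

Fix $\sigma$ for which at least half of the points are good. Fix also a permutation $\tau$ of $V$ that sends every point that is not good to a good point.

\subsection{The inductive step}

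\begin{lemma}\label{l:step}
Let $j\ge1$. Suppose that a list of $4d$ permutations of $W:=V^j$ defines a multigraph with $\gH\le B<\infty$. Then some list of $4d$ permutations of $V^{j+1}$ defines a multigraph with $\gH\le2t+B/2$.
\end{lemma}

\begin{proof}
The normalized adjacency matrix $A$ of the given multigraph is an average of $8d$ permutation matrices. Hence $A_t$ is the average of the matrices of $q$ permutations $\pi_1,\dots,\pi_q$ of $W$, with repetitions allowed.

Write the points of $V^{j+1}$ as $(w,z)\in W\times V$. The new list consists of the $d$ maps $(w,z)\mapsto(w,s_iz)$, together with $d$ copies of each of the following three permutations:
\begin{itemize}
\item $(w,z)\mapsto(w,\tau z)$;
\item $(w,z)\mapsto(\pi_{\sigma(z)}w,z)$;
\item the exchange of the last two coordinates of $V^{j+1}$.
\end{itemize}

Let $f$ map $V^{j+1}$ to a Hadamard space, and let $\cE$ be its energy with respect to the new list. Each of the four types of permutation has energy at most $4\cE$. Write $f_z:=f(\cdot,z)$. Below, $w$ and $z$ are independent and uniform, and $z'$ is drawn from $Q(z,\cdot)$.

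Consider the path
\[ (w,z),\quad(w,z'),\quad(\pi_{\sigma(z')}w,z'),\quad(\pi_{\sigma(z')}w,z). \]
Both $w$ and $\pi_{\sigma(z')}w$ are uniform and independent of $(z,z')$. By \eqref{e:hyp}, the mean squared lengths of the images of the three steps are thus at most $4\gamma\cE$, $4\cE$ and $4\gamma\cE$. Using \eqref{e:good}, we obtain
\[
\E\big[\mathbf 1_{z\text{ good}}\,\cE_{A_t}(f_z)\big]\le2\,\E\,\varrho\big(f(w,z),f(\pi_{\sigma(z')}w,z)\big)^2\le72\gamma\,\cE .
\]
Then \eqref{e:calculus} gives
\[ r:=\E\big[\mathbf 1_{z\text{ good}}\,\cR(f_z)\big]\le72\gamma N^2\Big(6+\frac{3B}t\Big)\cE . \]

If $z$ is not good, then $\tau z$ is good, and
\[ \cR(f_z)\le6\,\E_w\,\varrho\big(f(w,z),f(w,\tau z)\big)^2+3\cR(f_{\tau z}). \]
Since $\tau$ is a permutation, it follows that $\E\,\cR(f_z)\le4r+24\cE$.

Finally, start from a uniform point of $V^{j+1}$. Resample its first $j$ coordinates, exchange the last two, and resample the first $j$ again. The result is uniform and independent of the starting point. Therefore
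\[
\cR(f)\le3\big(2\,\E\,\cR(f_z)+4\cE\big)\le24r+156\,\cE\le\Big(10368\gamma N^2+156+\frac{5184\gamma N^2}tB\Big)\cE .
\]
By the choice of $t$, the last expression is at most $(2t+B/2)\cE$.
\end{proof}

\subsection{Completion of the proof}

Start with $4d$ copies of a cyclic permutation of $V$. The resulting multigraph is connected, so it has $\gH=B_1<\infty$. Iterating Lemma \ref{l:step} produces $8d$-regular multigraphs on $V^j$, for all $j\ge1$, with $\gH\le4t+2^{1-j}B_1$. These are Hadamard expanders. \qed

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:bernoulli}}

Take $K=I$, and let $\nu$ be the law of $(\mathrm{id},g)$ with $g\sim\mu$. For a unit vector $\xi$ we have $\|\xi-g_*\xi\|^2=2-2\langle\xi,\xi\circ g\rangle$, so $\kappa(\nu)=2(1-\lambda)$. The theorem now follows from Proposition \ref{p:transfer} and the example after it. \qed

\subsection{Proof of Corollary \ref{cor:local}}

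For $u,v\in V_R$, both $\boldsymbol f(u)$ and $\boldsymbol f(v)$ have the law of $\Phi$. The triangle inequality through $\bary(\Phi)$ bounds the left-hand side by $4\Var(\Phi)$.

For $\{u,v\}\in E_R$, the pair $(\boldsymbol f(u),\boldsymbol f(v))$ has the same law as the values of $\Phi$ at two adjacent vertices of $T_d$. By Theorem \ref{thm:bernoulli}, its mean squared distance is at least $2(1-2\sqrt{d-1}/d)\Var(\Phi)$. This proves the inequality.

For the last assertion, explore the ball around a fixed vertex in the configuration model. A cycle appears with probability $O_d\big((d-1)^{2R}/n\big)$, and conditioning on simplicity changes this by a bounded factor. Now apply Markov's inequality. \qed

\subsection{Proof of Theorem \ref{thm:dichotomy}}

\subsubsection*{Part \textup{(i)}}
Explicit expanders of every size exist (see, e.g., \cite{Al21}). So there are absolute constants $d_0$ and $c_0\in(0,1]$, and permutations $s_1,\dots,s_{d_0}$ of $[m]$, such that
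\[ \frac1{d_0}\sum_j\|\xi-\xi\circ s_j\|^2\ge c_0\|\xi^\perp\|^2\quad\text{for all }\xi\in\mathbb R^m. \]
Here $\xi^\perp:=\xi-\bar\xi$, and $\bar\xi$ is the mean of $\xi$. Define $G_m$ on $\{0,1\}^m$ by the maps $x\mapsto x\circ s_j$, together with $d_0$ copies of the map that flips the first bit. Semidirect product graphs of this kind appear in \cite{ALW01}.

Take $\Omega=\{0,1\}$ with the uniform measure, $I=[m]$ and $K=[m+1]$. Let $a$ be the inclusion. Let $b=s_j$ with probability $1/(2d_0)$ for each $j$. With the remaining probability $1/2$, let $b$ send $1$ to $m+1$ and fix all other points. Resampling a bit flips it with probability $1/2$, so $\cE_\nu(f)$ is at most the energy of $f$ on $G_m$. Moreover,
\[ \sum_{a,b}\nu(a,b)\|a_*\xi-b_*\xi\|^2\ge\frac{c_0}2\|\xi^\perp\|^2+\xi(1)^2 . \]
Since $|\bar\xi|\le|\xi(1)|+\|\xi^\perp\|$, we have
\[ \|\xi\|^2=m\bar\xi^2+\|\xi^\perp\|^2\le2m\,\xi(1)^2+3m\|\xi^\perp\|^2 . \]
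Hence $\kappa(\nu)\ge c_0/(6m)$. As $\cR(f)\le4\Var(f)$, Proposition \ref{p:transfer} gives $\gH(G_m)\le24m/c_0$.

\subsubsection*{Part \textup{(ii)}}
We may assume that $\gH(G)<\infty$. Represent $G$ by $d$ permutations. Apply Proposition \ref{p:gain} with all entries of $Q$ equal to $1/n$, and with $\gamma=\max\{1,\gH(G)\}$. Since there are no Hadamard expanders, $\log n<C_0\gamma\log(2d)$. By \eqref{e:trivial} we have $\gH(G)\ge1/4$, so $\gamma\le4\gH(G)$.

\subsubsection*{Part \textup{(iii)}}
We may assume that the group $\Gamma$ is infinite. Let $s_1,\dots,s_d$ generate it. Let $\mathcal K$ be the set of functions $\varphi(g)=\varrho(p,gp)^2$ that arise from an isometric action of $\Gamma$ on a Hadamard space and a point $p$, and that satisfy $\frac1d\sum_j\varphi(s_j)\le1$. Products and rescaling show that $\mathcal K$ is convex. It is pointwise bounded, and ultralimits show that it is closed. Thus $\mathcal K$ is compact in the topology of pointwise convergence.

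Put $c_1:=1/(C_0\log(2d))$, and let $D$ be an integer with $c_1\log D>1$. Let $\mathcal P_D$ be the convex set of finitely supported probability measures on $\Gamma$ whose atoms have mass at most $1/D$. We claim that
\begin{equation}\label{e:M}
M(\theta):=\max_{\varphi\in\mathcal K}\sum_g\theta(g)\varphi(g)\ge c_1\log D\quad\text{for every }\theta\in\mathcal P_D .
\end{equation}

Since $\varphi(g)=\varphi(g^{-1})$, we may assume that $\theta$ is symmetric. Choose a finite quotient $V$ of $\Gamma$ into which the support of $\theta$ injects. Let $Q$ be the transition matrix of right multiplication by a $\theta$-random element. Its entries are at most $1/D$.

For a Hadamard space $X$, the group $\Gamma$ acts isometrically on the normalized $\ell_2$-product $X^V$ by $(gf)(z)=f(zg)$. Taking a map $f\colon V\to X$ as the base point and rescaling, we get $\cE_Q(f)\le M(\theta)\,\cE_s(f)$. (If $\cE_s(f)=0$, then $f$ is constant.) Proposition \ref{p:gain} now gives $\max\{1,M(\theta)\}>c_1\log D$, which proves \eqref{e:M}.

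By the minimax theorem \cite{Si58}, there is a single $\varphi_D\in\mathcal K$ with $\sum_g\theta(g)\varphi_D(g)\ge c_1\log D$ for all $\theta\in\mathcal P_D$. Testing uniform measures on sets of size $D$, we see that fewer than $D$ elements $g$ satisfy $\varphi_D(g)<c_1\log D$.

Finally, choose integers $D_j$ with $c_1\log D_j\ge4^j$, and set $\varphi:=\sum_{j\ge1}2^{-j}\varphi_{D_j}$. Then $\varphi\in\mathcal K$, and the set $\{g\colon\varphi(g)<2^j\}$ is finite for every $j$. The action that defines $\varphi$ is therefore metrically proper. \qed

\subsection{Proof of Corollary \ref{cor:approx}}

Choose $m$ with $k\le2^m<2k$, and a surjection $p\colon\{0,1\}^m\to[k]$ whose fibers have at most two elements. Let $U$ be the image of $G_m$ under $p$, keeping loops and multiple edges. It has $O(k)$ edges.

Given $x_1,\dots,x_k$, put $f(v):=x_{p(v)}$ and $S:=k^{-2}\sum_{i,j}\varrho(x_i,x_j)^2$. Then $S/4\le\cR(f)\le4S$. The average over the edges of $U$ equals the energy $\cE$ of $f$ on $G_m$. By Theorem \ref{thm:dichotomy}(i) and \eqref{e:trivial},
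\[ S\le4Cm\,\cE\le64Cm\,S. \]
Since $m=O(\log k)$, the corollary follows. \qed

\end{document}
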